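\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\Leb}{\mathrm{Leb}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Interval exchanges with discrete spectrum]{Interval exchange transformations with prescribed discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Arnoux-Rauzy interval exchanges studied in \cite{acfh} give one-dimensional models for a set of rotations of the $2$-torus which has measure zero. We show that every minimal rotation of a torus, in any dimension $d$, is measure-theoretically isomorphic to a minimal and uniquely ergodic interval exchange, on a number of intervals which depends only on $d$. The same holds for every ergodic system with discrete spectrum whose group of eigenvalues is infinite and has finite rank. For this we define exchanges on a square array of intervals, in which the Rokhlin towers of small measure are used to prescribe the height of the remaining one. In the other direction, almost every rotation of the $d$-torus needs at least $d$ intervals, and almost every rotation of the infinite-dimensional torus is not a factor of any ergodic interval exchange.
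\end{abstract}
\maketitle

{\em Interval exchange transformations} generalize the rotations of the circle, which are the exchanges of two intervals. With more intervals the spectral resemblance is usually lost: for an irreducible permutation which is not a rotation, almost every exchange is weakly mixing \cite{af}. The search for exceptions goes back to questions of W. Veech \cite{vee}, and leads to a realization problem: {\em which ergodic rotations of compact abelian groups are measure-theoretically isomorphic to interval exchanges?} These rotations have zero entropy and rank one \cite{dj}, so the usual invariants give no obstruction. But the generic transformation has the same two properties, and it is not an interval exchange \cite{cd}.

The known answers concern special rotations. Nontrivial three-interval exchanges with discrete spectrum are built in \cite{fhz}. M. Guenais and F. Parreau \cite{gp} build some which are isomorphic to circle rotations or to odometers, and others with an eigenvalue group of infinite rank. P. Arnoux \cite{arn} found a semi-conjugacy from the Arnoux-Yoccoz exchange to the Tribonacci rotation of the $2$-torus, and other algebraic examples come from pseudo-Anosov maps, see \cite{ken} \cite{abhh}. Arnoux, J. Cassaigne, S. Ferenczi and P. Hubert \cite{acfh}, using \cite{bst}, prove that almost every Arnoux-Rauzy interval exchange is isomorphic to a rotation of the $2$-torus. The angles are then in the Rauzy gasket, whose Hausdorff dimension is smaller than two \cite{ahs}. As far as we know, there was no $d\geq 2$ for which a set of rotations of the $d$-torus of positive measure had been realized.\\

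In the present paper we solve the problem for all groups of finite dimension.

\begin{theorem}\label{main} For every $d\geq 0$ there is an integer $N(d)$ with the following property. Every ergodic system with discrete spectrum, whose group of eigenvalues is infinite and has rank at most $d$, is measure-theoretically isomorphic to a minimal and uniquely ergodic exchange of $N(d)$ intervals. \end{theorem}

There is no diophantine condition, and the group need not be finitely generated, so that odometers and solenoids are included.

\begin{corollary}\label{tori} Every minimal rotation of the $d$-torus is measure-theoretically isomorphic to a minimal and uniquely ergodic exchange of $N(d)$ intervals. Every minimal linear flow on the $(d+1)$-torus is measure-theoretically isomorphic to the vertical flow on a translation surface whose genus is bounded in terms of $d$. \end{corollary}

Neither the hypothesis on the rank nor the dependence on $d$ can be removed.

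\begin{theorem}\label{dim} The set of points of the $d$-torus whose coordinates are all eigenvalues of one ergodic exchange of $k$ intervals has Hausdorff dimension at most $k$. Thus $N(d)\geq d$, and Haar-almost every rotation of the infinite-dimensional torus is not a factor of any ergodic interval exchange. \end{theorem}

The method resembles that of Sections 3 and 4.4 of \cite{acfh}. There an exchange is defined on three disjoint intervals, each having for length a sum of two parameters, and this form is preserved by an explicit induction. When the partial quotients are large, most of the Rokhlin towers have small measure and can be treated as spacers; this identifies the exchange, with an ergodic measure, to a rank one system. Here we use many intervals of the same kind, and we put the small towers to work: their heights store integers, with which we adjust the height of the large tower. This realizes a wide class of rank one systems (Theorem \ref{real} below). We then show that the class contains a system having any given toral rotation as a factor (Proposition \ref{ret} below). Finally we turn the factor map into an isomorphism, by successive modifications in the spirit of \cite{ak}.

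\section{Basic definitions}

We write $\T=\R/\Z$ and $\ee(x)=e^{2\pi ix}$. The supremum norm of a vector is $|m|$, and $\|\cdot\|$ is the corresponding distance to zero in $\T$ or $\T^D$.

\begin{definition} An {\em exchange of $k$ intervals} is a bijection $T$ of $[0,1)$ which is a translation on each atom of a partition into $k$ intervals, closed on the left and open on the right. It is equipped with the Lebesgue measure $\Leb$. The {\em trajectory} of a point is the sequence of atoms visited by its orbit. \end{definition}

We also allow the domain to be a finite union of disjoint intervals of total length one, since these can be put end to end.

\begin{definition} A {\em Rokhlin tower} of {\em height} $h$ and {\em base} $F$ is a family of disjoint sets $F$, $TF$, \dots, $T^{h-1}F$, its {\em levels}. We use the same name for their union. \end{definition}

\begin{definition} An element $\theta$ of $\T$ is an {\em eigenvalue} of an ergodic system if $F\circ T=\ee(\theta)F$ for some nonzero $F$ in $L^2$. The system has {\em discrete spectrum} if these functions span $L^2$. The eigenvalues form a countable group $\Lambda$, whose {\em rank} is the dimension of $\Lambda\otimes{\mathbb Q}$. \end{definition}

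By the theorem of Halmos and von Neumann \cite{hvn}, two ergodic systems with discrete spectrum and the same eigenvalues are isomorphic.

\section{Rank one systems}
\subsection{Sequences of heights}\label{sy}

\begin{definition} A {\em sequence of heights} is an increasing sequence $h=(h_n)$ of positive integers whose ratios $a_n=h_{n+1}/h_n$ satisfy $\sum a_n^{-1/4}<+\infty$. The space $Y(h)$ is the set of sequences of integers $t=(t_n)$ with $0\leq t_n<h_n$ and $t_n\equiv t_{n+1}$ modulo $h_n$. \end{definition}

The $a_n$ need not be integers. If $t_{n+1}$ is uniformly distributed, each value of $t_n$ has a probability between $(1-1/a_n)/h_n$ and $(1+1/a_n)/h_n$. Hence $Y(h)$ carries a unique probability $\mu$ for which the law of $t_n$ is asymptotically uniform in total variation, and each value of $t_n$ has a probability between the two numbers $h_n^{-1}\prod_{m\geq n}(1\pm 1/a_m)$.

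We define $S$ almost everywhere by $(St)_n=t_n-1$ for all large $n$. Then $(Y(h),S,\mu)$ is the rank one system in which the $n$-th tower is cut into $\lfloor a_n\rfloor$ columns, which are stacked above enough spacers to reach the height $h_{n+1}$. The coordinate $t_n$ is the distance to the top. Changing finitely many $h_n$ gives an isomorphic system.

For a finite set $\Theta\subset\T$, let
$$E_n(h,\Theta)=\sum_{m\geq n}\Big(a_m^{-1/4}+a_m\sum_{\theta\in\Theta}\|h_m\theta\|\Big).$$
The $\theta$ such that $\sum a_m\|h_m\theta\|<+\infty$ form a group $\Gamma(h)$. For $\theta$ in $\Gamma(h)$ the limit $F_\theta=\lim\ee(\theta t_n)$ exists, and
\begin{equation}\label{eig} |F_\theta-\ee(\theta t_n)|\leq 2\pi E_n(h,\{\theta\}),\quad F_\theta\circ S=\ee(-\theta)F_\theta,\quad F_{\theta+\theta'}=F_\theta F_{\theta'}.\end{equation}
For $\Delta\subset\Gamma(h)$, we denote by $d_i(h,\Delta)$ the distance in $L^1(\mu)$ from the function $t_i$ to the linear span of the $F_\theta$, $\theta\in\Delta$. We say that $h'$ {\em agrees with $h$ up to $n$} if $h'_m=h_m$ for all $m\leq n$.

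\begin{lemma}\label{stab} Let ${\mathcal K}\subset\Gamma(h)$ be finite, with $d_i(h,{\mathcal K})<\alpha$. There is $\varepsilon>0$ such that the following holds for all large $n$. If $h'$ agrees with $h$ up to $n$, and $\kappa\mapsto\kappa'$ maps $\mathcal K$ onto a set ${\mathcal K}'$ with $E_n(h',{\mathcal K}')\leq\varepsilon$ and $h_n\|\kappa-\kappa'\|\leq\varepsilon$, then $d_i(h',{\mathcal K}')<\alpha$. \end{lemma}
{\bf Proof}\\
Choose coefficients with $\int|t_i-\sum c_\kappa F_\kappa|\,d\mu<\alpha$. For $n\geq i$, $t_i$ is the same bounded function of $t_n$ in both systems. By (\ref{eig}), this integral and the integral of $|t_i-\sum c_\kappa F_{\kappa'}|$ over $Y(h')$ are both as close as we wish to the average of $|t_i-\sum c_\kappa\ee(\kappa t_n)|$ over $0\leq t_n<h_n$. \qed

\subsection{Tame sequences}

The simplest sequences we can realize satisfy $h_{n+1}\geq h_n^{1+\eta}$. To deal with all rotations we need to allow smaller ratios, provided that the same inequality holds after division by a common factor.

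\begin{definition}\label{tame} Let $k\geq1$ and $0<\eta\leq1$. A sequence of heights is {\em $(k,\eta)$-tame} if for each $n$ there are a chain of divisors
$$1=G_{n,1}\mid G_{n,2}\mid\dots\mid G_{n,k}\mid h_n$$
and an index $i=i(n)$ such that $G_{n+1,j}=G_{n,j}$ for all $j\leq i$, and $a_n\geq(h_n/G_{n,i})^\eta$. \end{definition}

We can always increase $k$, by repeating the last divisor, and decrease $\eta$. When $a_n\geq h_n^\eta$ we can take $i(n)=1$, whatever the two chains are.

\begin{remark}\label{long} Let $i$ be the least index which is used infinitely often. Then $G_{n,i}$ is eventually constant. Hence, for each $\eta'<\eta$, we have $a_n\geq h_n^{\eta'}$ for infinitely many $n$. \end{remark}

\section{The new systems: exchanges on a square array}
\subsection{Array exchanges}

We fix $\nu\geq2$. The indices $i,j$ run from $1$ to $\nu$ and are read modulo $\nu$.

\begin{definition} Given positive numbers $x_{ij}=x_{ji}$ and $y_i$, the {\em array exchange} $T$ is defined on the union of the $\nu^2$ disjoint intervals $\Omega_{ij}=\{(i,j)\}\times[-y_i,x_{ij})$ by
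$$T(i,j,s)=\begin{cases}(j,\,i,\,s-y_j)&\text{if } s\geq0,\\ (i,\,j+1,\,s+x_{i,j+1})&\text{if } s<0.\end{cases}$$
We denote these two parts of $\Omega_{ij}$ by $I^+_{ij}$ and $I^-_{ij}$. \end{definition}

The images of $I^+_{ji}$ and $I^-_{i,j-1}$ are the parts $[-y_i,x_{ij}-y_i)$ and $[x_{ij}-y_i,x_{ij})$ of $\Omega_{ij}$. Thus $T$ is an exchange of $2\nu^2$ intervals.

\subsection{Induction}\label{sind}

Each of the following steps decreases one parameter, and is allowed when the new value is positive. The induced map on the smaller domain is the array exchange with the new parameters. We denote by $A_{ij}$ and $B_{ij}$ the trajectories of the current intervals $I^+_{ij}$ and $I^-_{ij}$, under the initial exchange, until they return to the current domain. At the beginning these words are single letters.

\subsubsection{Induction step ${\mathsf A}_{ij}={\mathsf A}_{ji}$, $i\neq j$.} We replace $x=x_{ij}$ by $x'=x-y_i-y_j$. For $s<0$, the point $(i,j-1,s)$ goes to $(i,j,s+x)$ and then to $(j,i,s+x-y_j)$, which have both been removed, and then to $(i,j,s+x')$. The same holds with $i$ and $j$ exchanged, and the other points return at once. Thus
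$$B_{i,j-1}\to B_{i,j-1}A_{ij}A_{ji},\qquad B_{j,i-1}\to B_{j,i-1}A_{ji}A_{ij}.$$

\subsubsection{Induction step ${\mathsf A}_{ii}$.} We replace $x_{ii}$ by $x_{ii}-y_i$. In the same way, $B_{i,i-1}\to B_{i,i-1}A_{ii}$.

\subsubsection{Induction step ${\mathsf B}_j$.} We replace $y_j$ by $y'_j=y_j-\sum_ix_{ji}$. For $s\geq0$, the point $(i,j,s)$ goes to $(j,i,s-y_j)$. It visits the removed parts of $\Omega_{ji}$, $\Omega_{j,i+1}$, \dots, $\Omega_{j,i-1}$, and arrives at $(j,i,s-y'_j)$. The other points return at once. Thus, for every $i$,
$$A_{ij}\to A_{ij}B_{ji}B_{j,i+1}\cdots B_{j,i-1}.$$

On a suspension surface, these steps are the Dehn twists of Penner's construction \cite{pen}, whose link with the Arnoux-Yoccoz example is described in \cite{ls}. We shall not need this interpretation.

In each step, the excursions cover exactly what has been removed. So at any time the initial domain is partitioned into $2\nu^2$ Rokhlin towers, with bases $I^\pm_{ij}$, whose levels are intervals. The length of $A_{ij}$ does not depend on $i$, and we call it $H_j$. We call $V_i$ the sum over $j$ of the lengths of the $B_{ij}$. At the beginning $H_i=1$ and $V_i=\nu$, and
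\begin{itemize}
\item ${\mathsf A}_{ij}$ adds $H_i+H_j$ to both $V_i$ and $V_j$, for $i\neq j$;
\item ${\mathsf A}_{ii}$ adds $H_i$ to $V_i$;
\item ${\mathsf B}_i$ adds $V_i$ to $H_i$.
\end{itemize}
The total length $\sum_{i,j}x_{ij}H_j+\sum_iy_iV_i$ is invariant. These rules on $H$ and $V$ do not involve the parameters, so we choose the steps first and the parameters afterwards. In this section, $C$ denotes constants which depend only on $\nu$.

\begin{lemma}\label{write} There is a constant $C_1$, depending only on $\nu$, with the following property. Let $\mathcal R$ be a set of indices, $G$ and $H'_l$, $l\in\mathcal R$, positive integers, and $M,R\geq1$. Suppose that
\begin{itemize}
\item for each $l$ in $\mathcal R$, $G$ divides $H_l$, $V_l$ and $H'_l$, while $H_l\leq M$ and $H'_l-V_l\geq C_1R^2M$;
\item among the $H_l$, $l\in\mathcal R$, and their differences, there are numbers $G=w_0<w_1<\dots<w_s$ with $w_{j+1}\leq Rw_j$ and $M\leq Rw_s$.
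\end{itemize}
Then there are integers $k_{ll'}=k_{l'l}\geq1$, $l,l'\in\mathcal R$, with $k_{ll'}\leq C_1R^2$ for $l\neq l'$, such that applying each ${\mathsf A}_{ll'}$ $k_{ll'}$ times, and then each ${\mathsf B}_l$ once, replaces $(H_l,V_l)$ by $(H'_l,H'_l-H_l)$ for all $l$ in $\mathcal R$. \end{lemma}
{\bf Proof}\\
After dividing by $G$, we may suppose that $G=1$. We use column vectors indexed by $\mathcal R$, and put $U=H'-H-V$. The equation to solve is $PH=U$, where $P$ is the symmetric matrix with $P_{ll'}=k_{ll'}$ for $l\neq l'$ and $P_{ll}=\sum_{l'}k_{ll'}$.

Write $w_j=f_j\cdot H$, where $f_j$ has entries in $\{0,\pm1\}$. A first symmetric integer solution is
$$P^0=Uf_0^T+f_0U^T-(U\cdot H)f_0f_0^T.$$
The greedy algorithm writes each $H_l$ as a combination of the $w_j$, and each $w_j$, $j\geq1$, as a combination of the previous ones, with integer coefficients between $0$ and $R$. Each of these identities gives an integer vector orthogonal to $H$, of norm at most $CR$. Modulo these vectors every basis vector is a multiple of $f_0$, so they contain a basis $(v_j)$ of the hyperplane $H^\perp$. The matrices $v_jv_{j'}^T+v_{j'}v_j^T$ span the space of real symmetric matrices which vanish on $H$. By rounding coefficients, every real symmetric solution is therefore within $C'R^2$ of an integer one, for a constant $C'\geq1$.

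We apply this to the real solution whose off-diagonal entries are all $2C'R^2$. We get $1\leq k_{ll'}\leq3C'R^2$ for $l\neq l'$. Then $k_{ll}H_l=U_l-\sum_{l'\neq l}k_{ll'}(H_l+H_{l'})$ is positive if $C_1$ is large enough. \qed

\subsection{Rokhlin towers}

\begin{theorem}\label{real} If $h$ is $(k,\eta)$-tame, then $(Y(h),S,\mu)$ is isomorphic to a minimal and uniquely ergodic array exchange, with $\nu$ depending only on $k$ and $\eta$. \end{theorem}
{\bf Proof}\\
By Remark \ref{long}, after halving $\eta$ we may suppose that $i(n)=1$ infinitely often. Let $p=\lceil15/\eta\rceil$ and $\nu=1+k(p+4)$. We split the indices other than $1$ into sets ${\mathcal R}_1,\dots,{\mathcal R}_k$ of $p+4$ elements. We replace a long initial segment of $h$ by the single term $h_0=1$, with $i(0)=1$. Thus all the $a_n$ are as large as we need, compared with any constant depending on $\nu$.

When $G$ divides $M$, the {\em scale} $(G,M)$ is the set of the numbers $G\lfloor(M/G)^{s/p}\rfloor$, $0\leq s\leq p$. It goes from $G$ to $M$ with ratios at most $2(M/G)^{1/p}$. To {\em store} it in ${\mathcal R}_j$ means to give to $p+2$ of the $H_l$, $l\in{\mathcal R}_j$, the values $M$ and $M+w$, for $w$ in the scale. Two indices of ${\mathcal R}_j$ remain free.\\

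{\em The sequence of steps.} We group the steps into stages, so that at the beginning of stage $n$:
\begin{itemize}
\item[(a)] $H_1=h_n$, and $H_l\leq2h_n$, $V_l\leq5\nu h_n$ for all $l$;
\item[(b)] for each $j$, $G_{n,j}$ divides $H_l$ and $V_l$ for all $l$ in ${\mathcal R}_j\cup\{1\}$;
\item[(c)] for each $j$, the $H_l$, $l\in{\mathcal R}_j$, and their differences contain a scale $(G_{n,j},M_j)$ with $G_{n,j+1}\leq M_j\leq h_n$, where $G_{n,k+1}$ means $h_n$.
\end{itemize}
This is true for $n=0$. To describe stage $n$, put
$$i=i(n),\quad G=G_{n,i},\quad {\mathcal R}={\mathcal R}_i\cup\dots\cup{\mathcal R}_k,\quad W=\lfloor a_n^{1/2}\rfloor h_n,\quad R=2a_n^{1/10}.$$
Tameness gives $W/G\leq a_n^{3/(2\eta)}$, hence $2(W/G)^{1/p}\leq R$. The stage has four parts.

(1) For each $l$ in $\mathcal R$ we apply ${\mathsf A}_{1l}$ $\lfloor W/(6h_n)\rfloor$ times. This adds at most $W/2$ to each of these $V_l$, and at most $\nu W$ to $V_1$.

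(2) By (c), the union of the scales of ${\mathcal R}_i,\dots,{\mathcal R}_k$ goes from $G$ to $h_n$ with ratios at most $R$. We apply Lemma \ref{write} to $\mathcal R$, with $M=2h_n$. We store the scale $(G,W)$ in ${\mathcal R}_i$, and give the value $W$ to all the other $H_l$, $l\in\mathcal R$. This is possible because $W/3\geq C_1R^2M$.

(3) Using the scale $(G,W)$, we apply Lemma \ref{write} to ${\mathcal R}\cup\{1\}$, with $M=2W$. We give to $H_1$ the value $h_{n+1}$, and store $(G_{n+1,j},h_{n+1})$ in ${\mathcal R}_j$ for each $j\geq i$. The free indices $u,v$ of ${\mathcal R}_i$ receive $H_u=h_{n+1}+h_n$ and $H_v=h_{n+1}+W$, and the other free indices of $\mathcal R$ receive $h_{n+1}$. This is possible because $R^2W\leq4a_n^{-3/10}h_{n+1}$.

(4) At this point $V_1=h_{n+1}-h_n$, and $V_l=H_l-W$ for $l\in{\mathcal R}_j$, $j>i$. We apply ${\mathsf A}_{1u}$ once, and ${\mathsf A}_{lv}$ once for each such $l$. This gives $V_1=3h_{n+1}$ and $V_l=2H_l+h_{n+1}$, which is a multiple of $G_{n+1,j}$.

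All the numbers attached to ${\mathcal R}_i$ remain multiples of $G=G_{n+1,i}$, and those attached to ${\mathcal R}_j$, $j<i$, have not changed. Thus (a), (b), (c) hold for $n+1$.

Let $k_n$ be the number of steps ${\mathsf A}_{11}$ in part (3). The other contributions to $h_{n+1}$ amount to at most $CR^2W$, so
\begin{equation}\label{kn} k_nh_n\geq(1-a_n^{-1/4})h_{n+1}.\end{equation}
By the rules of Section \ref{sind}, each new word $A_{j1}$ contains $k_n$ consecutive copies of the old $A_{11}$, and the new $A_{11}$ ends with them. As $i(n)=1$ infinitely often, every induction step is used infinitely often.\\

{\em The parameters.} At the beginning of stage $N$, put $x_{11}=1/h_N$ and all the other parameters equal to zero, and undo the previous steps. This gives nonnegative initial parameters with total length one. We take a limit point of them as $N\to+\infty$. For this limit, the parameters remain nonnegative along our infinite sequence of steps.

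Undoing ${\mathsf B}_1$ and then $k_n$ steps ${\mathsf A}_{11}$ multiplies $x_{11}$ by at least $k_n$. Hence, by (\ref{kn}), at the beginning of stage $n$ we have
\begin{equation}\label{big} h_nx_{11}\geq\prod_{m\geq n}(1-a_m^{-1/4}).\end{equation}
Thus $x_{11}$ is positive at all times. Since every step is used infinitely often, the same is true successively for $y_1$, the $x_{1j}$, the $y_j$ and the $x_{ij}$. So we have an array exchange $T$ for which all our steps are allowed. Each parameter is subtracted infinitely often from another one, hence all of them tend to zero.\\

{\em Isomorphism.} Let $\tau_n$ be the tower of base $I^+_{11}$ at the beginning of stage $n$. It has height $h_n$, and $\Leb(\tau_n)\to1$ by (\ref{big}). Let $\tau'_{n+1}$ be the union of the top $k_nh_n$ levels of $\tau_{n+1}$. It consists of $k_n$ complete passages through $\tau_n$, and $\sum\Leb(\tau_n\setminus\tau'_n)<+\infty$ by (\ref{kn}). Almost every point is in infinitely many $\tau_n$ and in finitely many $\tau_n\setminus\tau'_n$. As $\tau'_{n+1}\subset\tau_n$, it is in $\tau'_n$ for all large $n$.

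For these $n$, let $t_n$ be the number of levels of $\tau_n$ above the point. Then $t_n\equiv t_{n+1}$ modulo $h_n$, so these numbers define an element of $Y(h)$. This map is injective because the lengths of the levels tend to zero. It sends $\Leb$ to $\mu$ because the law of $t_n$ is asymptotically uniform, and it conjugates $T$ to $S$.\\

{\em Minimality.} The rules of Section \ref{sind} append $A_{ij}$ to $B_{i,j-1}$, and all the $B_{jl}$ to $A_{ij}$. The graph of this relation is strongly connected, and every step is used infinitely often. So every late enough tower passes through all the towers of any given time, and all orbits are dense.\\

{\em Unique ergodicity.} Take $n\geq1$ with $i(n)=1$. We look at the proportion of a word which is made of the words $A_{j1}$, $1\leq j\leq\nu$, of the beginning of stage $n$. After part (2), each $A_{jl}$, $l\neq1$, has length between $W$ and $2W$, and contains $\lfloor W/(6h_n)\rfloor$ copies of $A_{l1}$. So the proportion is at least $1/C$ in every word $A_{jl}$. The words $B_{jl}$ then have length at most $CW$, and the steps $\mathsf A$ of part (3) append to each of them words $A_{j'l'}$ of total length at least $W$. At that moment the proportion is at least $1/C$ in all the $2\nu^2$ words.

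By (\ref{kn}), at least half of each $A_{j1}$ corresponds to passages through $\tau_{n-1}$. Therefore $\mu'(\tau_{n-1})\geq1/C$ for every invariant probability $\mu'$, and $\mu'\geq\Leb/C$ on each level of $\tau_{n-1}$. Letting $n$ tend to infinity, we get the same inequality on every interval. If $\mu'$ is ergodic, this forces $\mu'=\Leb$. \qed

\section{Return times of a rotation}

In this section, $C$ denotes constants which depend only on the dimension $D$.

\begin{proposition}\label{ret} For each $D\geq1$ there exist $0<\eta\leq1$ and $C$ with the following property. Let $\Phi\in\T^D$ and $C\leq Q\leq X$, and suppose that
\begin{equation}\label{hyp} \text{for all } m\in\Z^D \text{ with } |m|\leq Q,\quad m\cdot\Phi=0\ \text{ or }\ \|m\cdot\Phi\|>Q/X.\end{equation}
Then there are a $(2D+4,\eta)$-tame sequence $(g_n)_{n\geq1}$ with $X\leq g_1\leq3X$, and numbers $Q_n\geq Q^\eta$, such that
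$$\frac{g_{n+1}}{g_n}\geq Q_n,\qquad \frac{g_{n+1}}{g_n}\|g_n\Phi\|\leq\frac1{Q_n},$$
and each interval $[A,A^2]$ contains $Q_n$ for at most $C$ values of $n$. \end{proposition}

For given $\Phi$ and $Q$, (\ref{hyp}) holds for all large $X$. The last assertion implies that, for each $\alpha>0$, $\sum Q_n^{-\alpha}$ is finite and tends to zero as $Q\to+\infty$, uniformly in $\Phi$ and $X$.

\subsection{Two diophantine lemmas}

We use Khintchine's quantitative form of Kronecker's theorem (\cite{cas}, Chapter V, Theorem XVII). It says that there is $c>0$, depending only on the dimension, such that a point $\beta$ is at distance at most one from a lattice whenever $\|w\cdot\beta\|\leq c|w|$ for all $w$ in the dual lattice.

\begin{lemma}\label{kro} There is $C_0\geq1$, depending only on $D$, with the following property. Let $\Psi\in\T^D$, $Z\geq2C_0$ and $\delta>0$. Suppose that each $m\in\Z^D$ with $Z\|m\cdot\Psi\|\leq C_0$ satisfies $Z\|m\cdot\Psi\|\leq\delta|m|$. Then $\|z\Psi\|\leq C_0\delta$ for some integer $z$ in $[Z,3Z]$. \end{lemma}
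{\bf Proof}\\
We lift $\Psi$ to $\R^D$ and take $C_0=\max(1,2/c)$. Consider the lattice of the points $(z/Z,(z\Psi-n)/(C_0\delta))$, $z\in\Z$, $n\in\Z^D$, and let $\beta=(2,0)$. The dual vectors are $w=(w_0,-C_0\delta m)$, with $w_0=Z(m_0+m\cdot\Psi)$. If $|w_0|>C_0$, then $c|w|\geq1$. Otherwise $|w_0|=Z\|m\cdot\Psi\|$, and $\|w\cdot\beta\|\leq2\delta|m|\leq c|w|$. \qed\\

The next lemma provides the common divisors.

\begin{lemma}\label{fac} There is $c_1>0$, depending only on $D$, such that the following holds with $\varepsilon_m=c_1|m|^{-D-1}$. For every $\Psi\in\T^D$ and real $Y\geq1$, there is an integer $g$ in $[Y/2,Y]$ such that, whenever $m\neq0$ and $\|gm\cdot\Psi\|\leq\varepsilon_m$, we have $\|gm\cdot\Psi\|/g=\|bm\cdot\Psi\|/b$ for some integer $1\leq b\leq\min(g,1/\varepsilon_m)$. \end{lemma}
{\bf Proof}\\
Fix $m$, and consider the integer points $(g,n)$ of the parallelogram $|g|\leq Y$, $|gm\cdot\Psi-n|\leq\varepsilon_m$. If they span the plane, there are at most $16Y\varepsilon_m$ of them, by Pick's formula for their convex hull. Otherwise, those with $g\geq1$ are the multiples of one point $(b,n_0)$, and they satisfy the required equality. They violate the conclusion only if $b>1/\varepsilon_m$, and then there are at most $Y\varepsilon_m$ of them. So at most $16Y\sum\varepsilon_m$ values of $g$ are excluded. For small $c_1$ this is less than $Y/4$, while $[Y/2,Y]$ contains at least $Y/4$ integers. \qed\\

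We call an integer {\em regular} if it is obtained from $G=1$ by at most $2D+3$ operations $G\to gG$, where $g$ is given by Lemma \ref{fac} for $\Psi=G\Phi$. We can apply the lemma to each factor in turn, starting from the last one; each time $m$ is replaced by $bm$, and the distance to zero does not increase. This gives $\tau\geq1$, depending only on $D$, such that for regular $G$ and $m\neq0$,
\begin{equation}\label{reg} \|Gm\cdot\Phi\|\leq(2|m|)^{-\tau}\ \Longrightarrow\ \frac{\|Gm\cdot\Phi\|}G=\frac{\|bm\cdot\Phi\|}b\ \text{ for some } 1\leq b\leq(2|m|)^\tau.\end{equation}
We put $\sigma=1/(2\tau+2)$. We now prove Proposition \ref{ret}, always supposing that $Q$ is large enough.

\subsection{Orders of magnitude}

We first choose numbers $\xi_n$ which will be close to $\log g_n$. Let $\mathcal M$ be the set of $m$ in $\Z^D$ with $|m|>Q$ and $m\cdot\Phi\neq0$. For $m$ in $\mathcal M$, put
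$$c(m)=\sigma\log|m|,\qquad r(m)=\log\frac{|m|}{\|m\cdot\Phi\|}.$$
We represent $\Phi$ in $[0,1)^D$, and choose $\tilde m=(m,m_0)\in\Z^{D+1}$ with $|m\cdot\Phi+m_0|=\|m\cdot\Phi\|$.

Let $A\geq1$, and suppose that $\tilde m$ is in the linear span of vectors $\tilde m_j$ with $c(m_j)\leq A$. By Cramer's rule, it is a combination of at most $D+1$ of them, with coefficients bounded by $C|m|e^{DA/\sigma}$. It follows that
\begin{equation}\label{cra} r(m)\geq\min_jr(m_j)-CA.\end{equation}

Let $\xi_1=\log X$ and $c_0=\sigma\log Q$. For real $\xi$, define
$$q(\xi)=\min\Big(c_0+|\xi-\xi_1|,\ \inf_{m\in\mathcal M}\big(c(m)+|\xi-r(m)|\big)\Big),$$
$$\rho(\xi)=\inf\{r(m):\ m\in{\mathcal M},\ r(m)-c(m)\geq\xi\}.$$
The function $q$ is $1$-Lipschitz, with $q\geq c_0=q(\xi_1)$. The function $\rho$ is nondecreasing, its infimum is attained when it is finite, and $\rho(\xi)-\xi\geq q(\xi)/2$.

By (\ref{cra}), vectors $\tilde m$ with $c(m)\leq A$ whose $r(m)$ are more than $CA$ apart are linearly independent, so there are at most $D+1$ of them. Hence
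\begin{equation}\label{win} \{q<A\}\ \text{ is covered by } D+2 \text{ intervals of length } CA.\end{equation}

Starting from $L_1=\sigma c_0$, we define
$$s_n=\frac\sigma4\,q(\xi_n+L_n),\qquad \xi_{n+1}=\xi_n+L_n-s_n,$$
$$L_{n+1}=\min\big(\rho(\xi_{n+1})-\xi_{n+1},\ L_n+\sigma(\xi_{n+1}-\xi_n)\big).$$
Using the Lipschitz property of $q$, we get inductively
\begin{equation}\label{len} \sigma q(\xi_n)\leq L_n\leq\rho(\xi_n)-\xi_n,\qquad s_n\leq L_n/2\leq\xi_{n+1}-\xi_n\leq L_n.\end{equation}
The numbers $\gamma_n=\xi_n-L_n/\sigma$ are nonnegative and nondecreasing.

The points $\xi_n$ with $L_n\in[A,2A]$ are $A/2$ apart, and satisfy $q(\xi_n)\leq2A/\sigma$. If $s_n\in[A,2A]$, then $2A/\sigma\leq q(\xi_{n+1})\leq10A/\sigma$, so these points $\xi_{n+1}$ are $A$ apart. Thus (\ref{win}) shows that
\begin{equation}\label{cnt} [A,2A] \text{ contains } L_n \text{ or } s_n \text{ for at most } C \text{ values of } n.\end{equation}

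\subsection{Chains of divisors}

Let $K\geq1/\sigma$ be a large constant, on which the constants $C$ of this subsection do not depend. To each $n$ we attach a list of {\em marks} $1=n_1<\dots<n_j\leq n$, the last of which satisfies $\xi_n-\gamma_{n_j}\leq KL_n$. The first list is $(1)$. To go from $n$ to $n+1$, we take the first mark $n_i$ such that $\xi_n-\gamma_{n_i}\leq KL_n$, and erase the following ones. Then we append the mark $n+1$ if $\xi_{n+1}-\gamma_{n_i}>KL_{n+1}$.

\begin{lemma}\label{dep} If $K$ is large enough, no list has more than $2D+3$ marks. \end{lemma}
{\bf Proof}\\
Consider a list $n_1<\dots<n_j$, and let $M_i$ be the maximum of $L_n$ for $n_i\leq n\leq n_j$. By (\ref{cnt}), $\xi_{n_j}-\gamma_{n_i}\leq CM_i$. For $n_{i+1}\leq n\leq n_j$ we have $KL_n<\xi_n-\gamma_{n_i}$: for $n<n_j$ this is because $n_{i+1}$ was not erased, and for $n=n_j$ because $n_j$ was appended. Hence
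\begin{equation}\label{drop} KM_{i+1}\leq CM_i.\end{equation}
For large $K$, the maximum $M_i$ is therefore attained before $n_{i+1}$, and $\xi_{n_{i+1}}-\xi_{n_i}\geq M_i/2$.

Since $K\sigma\geq1$, no mark is appended when $L_{n+1}=L_n+\sigma(\xi_{n+1}-\xi_n)$. So for each $i\geq2$ there is $m_i$ in $\mathcal M$ with
$$r(m_i)=\rho(\xi_{n_i})=\xi_{n_i}+L_{n_i},\qquad c(m_i)\leq L_{n_i}.$$
Suppose that $\tilde m_i$ is in the span of $\tilde m_{i+2},\dots,\tilde m_j$. Then $r(m_i)\geq\xi_{n_{i+2}}-CM_{i+2}$ by (\ref{cra}), while $r(m_i)\leq r(m_{i+2})\leq\xi_{n_{i+2}}+M_{i+2}$. By (\ref{len}) we get $q(r(m_i))\leq CM_{i+2}$, and so
$$\xi_{n_{i+1}}\geq\xi_{n_i+1}=r(m_i)-s_{n_i}\geq\xi_{n_{i+2}}-CM_{i+2}.$$
This gives $M_{i+1}\leq CM_{i+2}$, which contradicts (\ref{drop}) for large $K$. Thus $\tilde m_2,\tilde m_4,\dots$ are linearly independent, and $\lfloor j/2\rfloor\leq D+1$. \qed\\

When a mark $n$ is created, Lemma \ref{fac} gives it an integer $G(n)$ in $[e^{\gamma_n}/2,e^{\gamma_n}]$, as a multiple of the integer of the preceding mark in the list, or of $1$ if $n=1$. These integers are regular by Lemma \ref{dep}.

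Fix $n$, let $G$ be the integer of the last mark of its list, and put $Z=e^{\xi_n}/G$. Then $Z\geq e^{L_n/\sigma}$. We check the hypothesis of Lemma \ref{kro} for $\Psi=G\Phi$ and $\delta=C_0e^{-L_n}$. Let $0<Z\|Gm\cdot\Phi\|\leq C_0$. There is nothing to prove if $|m|\geq e^{L_n}$. Otherwise (\ref{reg}) applies, and gives $w=bm$ with $|w|\leq(2|m|)^{\tau+1}$ and
$$Z\|Gm\cdot\Phi\|=e^{\xi_n}\|w\cdot\Phi\|/b.$$
If we had $|w|\leq Q$, then (\ref{hyp}) would give $|m|\leq Q/b\leq C_0$, hence $Q\leq C_0(2C_0)^\tau$, which is excluded. So $w$ is in $\mathcal M$, and
$$Z\|Gm\cdot\Phi\|=|m|e^{\xi_n-r(w)}\leq C_0.$$
As $|w|$ is large, $|m|/C_0\geq|w|^\sigma$, hence $r(w)-c(w)\geq\xi_n$. Therefore $r(w)\geq\rho(\xi_n)\geq\xi_n+L_n$, which gives the required inequality.

Lemma \ref{kro} now provides a multiple $g_n$ of $G$ with
$$e^{\xi_n}\leq g_n\leq3e^{\xi_n},\qquad \|g_n\Phi\|\leq C_0^2e^{-L_n}.$$
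Its chain of divisors is $1,G(n_1),\dots,G(n_j)$, with the last term repeated to reach the length $2D+4$. We have $e^{L_n/2}/3\leq g_{n+1}/g_n\leq3e^{L_n-s_n}$. The last mark $n_i$ which is kept from $n$ to $n+1$ satisfies $g_n/G(n_i)\leq6e^{KL_n}$. In view of (\ref{cnt}), all the assertions hold with $Q_n=e^{s_n/2}$ and $\eta=\min(1/(4K),\sigma^2/8)$. Proposition \ref{ret} is proved. \qed

\section{Isomorphism}

We fix an infinite countable subgroup $\Lambda$ of $\T$, of rank at most $d$. It is dense. Let $\bar\Lambda$ be the group of the $\kappa$ in $\T$ such that $j\kappa\in\Lambda$ for some $j\geq1$. Every finitely generated subgroup of $\bar\Lambda$ has $d+1$ generators, since its torsion is cyclic. We put $D=d+2$ and take $\eta$ from Proposition \ref{ret}.

\begin{definition} An index $n$ is {\em long} if $a_n\geq h_n^{\eta/3}$. A sequence of heights is {\em admissible} if it is $(2D+5,\eta/4)$-tame and has infinitely many long indices. \end{definition}

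We shall approximate a coordinate $t_i$ by eigenfunctions with arbitrary eigenvalues. Then we move these eigenvalues, one at a time, into $\bar\Lambda$, and finally into $\Lambda$. Each operation replaces the tail of the sequence after a long index.

\subsection{Moving an eigenvalue}

\begin{lemma}\label{graft} Let $h$ be admissible, ${\mathcal K}\subset\Gamma(h)$ finite, $\theta\in\Lambda$ and $\varepsilon>0$. For arbitrarily large $n$, there are an admissible $h'$ which agrees with $h$ up to $n$, and a map $\kappa\mapsto\kappa'$ from $\mathcal K$ onto a set ${\mathcal K}'$, such that
\begin{itemize}
\item[(i)] $E_n(h',{\mathcal K}')<\varepsilon$, $h_n\|\kappa-\kappa'\|<\varepsilon$ for all $\kappa$, and $\theta\in\Gamma(h')$;
\item[(ii)] $\kappa'=\kappa$ on ${\mathcal K}\cap\bar\Lambda$, and if ${\mathcal K}\setminus\bar\Lambda$ is not empty, one of its elements is sent into $\Lambda$;
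\item[(iii)] $d_i(h',\Gamma(h'))=0$ for all $i$.
\end{itemize} \end{lemma}
{\bf Proof}\\
We choose $Q$ large, and then a large long index $n$. Let $\Phi_0\in\T^{d+1}$ be a system of generators of the group generated by $\theta$ and ${\mathcal K}\cap\bar\Lambda$. If there is an element $\kappa^*$ in ${\mathcal K}\setminus\bar\Lambda$, we send it to some $\lambda\in\Lambda$ with $\|\lambda-\kappa^*\|\leq1/(nh_{n+1})$. Otherwise we put $\lambda=0$.

Let $\Phi=(\Phi_0,\lambda)$ and $X=h_n^{1+\eta/4}$. No integer relation between the coordinates of $(\Phi_0,\kappa^*)$ involves $\kappa^*$, so (\ref{hyp}) holds for large $n$. We take $g_l$ and $Q_l$ from Proposition \ref{ret}, and put $Q_0=Q^\eta$ and $J_l=\min(Q_{l-1},Q_l)^{1/4}$. The new tail is
$$h'_{n+l}=b_l=j_lg_l,\qquad l\geq1,$$
where the integers $1\leq j_l\leq J_l$ are chosen below. For any such choice, $(b_l)$ is $(2D+4,\eta/2)$-tame with the same chains as $(g_l)$, and
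$$b_{l+1}/b_l\geq Q_l^{3/4},\qquad (b_{l+1}/b_l)\|b_l\Phi\|\leq Q_l^{-3/4},\qquad h_n^{1+\eta/4}\leq b_1\leq h_{n+1}.$$
Thus $h'$ is admissible, by Remark \ref{long}. The last inequality bounds $(b_1/h_n)\|h_n\kappa\|$ by $a_n\|h_n\kappa\|$, which tends to zero for $\kappa$ in $\mathcal K$. This proves what (i) requires of $\theta$, of $\kappa^*$ and of ${\mathcal K}\cap\bar\Lambda$.\\

{\em Choice of the multipliers.} We follow a family of real sequences $(\alpha_l)$. Each remaining $\kappa$ in $\mathcal K$ gives one, which starts at $l=0$ from a lift of $\kappa$. Each $i\geq1$ gives one, denoted by $(\alpha^i_l)$, which starts at $l=i$ from $\alpha^i_i=1/b_i$. In all cases, $\alpha_l$ is then a multiple of $1/b_l$ nearest to $\alpha_{l-1}$. We write $\alpha_l=\alpha_{l-1}+\delta_l/b_l$, so that $|\delta_l|=\|j_lg_l\alpha_{l-1}\|\leq1/2$.

Let ${\mathcal S}_A=\{l:J_l\leq A\}$ and $\varepsilon_l=\exp(-\sqrt{\log J_l})$. For large $A$, Proposition \ref{ret} gives
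\begin{equation}\label{few} \#{\mathcal S}_A\leq C\log\log A,\qquad \varepsilon(A):=\sum_{l\notin{\mathcal S}_A}\varepsilon_l\leq C\exp(-\sqrt{\log A}).\end{equation}
We choose the $j_l$ in turn, so that $|\delta_l|\leq\varepsilon_l$ for the sequences coming from $\mathcal K$, and for the $\alpha^i$ with $i<l$ and $J_i\leq J_l$. There are at most $\#{\mathcal K}+C\log\log J_l$ conditions. So Dirichlet's theorem provides such a $j_l\leq J_l$, if $Q$ is large.

As $J_l\to+\infty$, each of our sequences satisfies $\sum|\delta_l|<+\infty$, and has a limit $\alpha$. For $l\geq1$ in its range, $b_l\alpha_l$ is an integer, whence
$$\sum_l\frac{b_{l+1}}{b_l}\|b_l\alpha\|\leq\sum_l\sum_{m>l}|\delta_m|\frac{b_{l+1}}{b_m}\leq2\sum_m|\delta_m|.$$
So $\alpha$ is in $\Gamma(h')$. For the sequence coming from $\kappa$ we put $\kappa'=\alpha$. Then $b_1\|\kappa-\kappa'\|\leq\sum|\delta_l|\leq\sum\varepsilon_l$, which is small for large $Q$. This gives (i) and (ii).\\

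{\em Separation of points.} On $Y(h')$, let $u_l=t_{n+l}/b_l\in[0,1)$. For $l>i$ we have $\alpha^i_lt_{n+l}\equiv\alpha^i_{l-1}t_{n+l-1}+\delta^i_lu_l$ modulo one. Hence the limit $\alpha^i$ satisfies
$$F_{\alpha^i}=\ee\Big(u_i+\sum_{l>i}\delta^i_lu_l\Big).$$
Put $\zeta=2^{\#{\mathcal S}_A}\varepsilon(A)$. Let $Y_A$ be the set of points such that $\zeta<u_l<1-\zeta$ for all $l$ in ${\mathcal S}_A$ with $b_l\zeta\geq1$. Its complement has measure at most $C\zeta\,\#{\mathcal S}_A$, which tends to zero by (\ref{few}). So almost every point is in $Y_A$ for arbitrarily large integers $A$.

Let $t\in Y_A$, and let $t'$ be any point at which all the $F_{\alpha^i}$ take the same values as at $t$. Put $v_l=u_l(t)-u_l(t')$. For $i$ in ${\mathcal S}_A$, our choice of the multipliers gives
$$\|v_i\|\leq\varepsilon(A)+\frac12\sum_{l\in{\mathcal S}_A,\ l>i}|v_l|.$$
Moreover $\|v_i\|\leq\zeta$ implies $|v_i|=\|v_i\|$. This follows from the definition of $Y_A$ if $b_i\zeta\geq1$, and otherwise from the fact that $b_iv_i$ is an integer. By induction, the $s$-th largest element $i$ of ${\mathcal S}_A$ satisfies $|v_i|\leq2^{s-1}\varepsilon(A)\leq\zeta$. If this holds for arbitrarily large $A$, then $t=t'$.

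Thus the $F_\alpha$, $\alpha\in\Gamma(h')$, generate the $\sigma$-algebra modulo null sets. Their linear span is an algebra of bounded functions which contains the constants and is stable under conjugation. So it is dense in $L^2$, which proves (iii). \qed

\subsection{Removing a root}

An element of $\bar\Lambda\setminus\Lambda$ cannot be moved in this way, because a small perturbation would violate (\ref{hyp}). We move it instead by a definite amount, and correct the error with a new eigenfunction.

\begin{lemma}\label{root} Let $h$ be admissible, and let $\Delta$ be a finitely generated subgroup of $\bar\Lambda\cap\Gamma(h)$, not contained in $\Lambda$, with $d_i(h,\Delta)<\alpha$. Let $\Theta\subset\Delta\cap\Lambda$ be finite and $\varepsilon>0$. For arbitrarily large $n$, there are an admissible $h'$ which agrees with $h$ up to $n$, and a finitely generated subgroup $\Delta'$ of $\bar\Lambda\cap\Gamma(h')$ containing $\Theta$, such that
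$$E_n(h',\Theta)<\varepsilon,\qquad d_i(h',\Delta')<\alpha,\qquad [\Delta'+\Lambda:\Lambda]<[\Delta+\Lambda:\Lambda].$$ \end{lemma}
{\bf Proof}\\
The group $\Delta/(\Delta\cap\Lambda)$ is finite and nontrivial. So there are a prime $p$, a homomorphism $\chi:\Delta\to\frac1p\Z/\Z$ which vanishes on $\Delta\cap\Lambda$, and $\kappa$ with $\chi(\kappa)=1/p$. Let $\Delta_0$ be the kernel of $\chi$, and $\Phi_0\in\T^{d+1}$ a system of generators of $\Delta_0$. We choose successively $Q$, an integer $z$, and a long index $n$, each one large with respect to the previous ones.

On the torsion of $\Delta$, which is a finite subgroup of $\T$, $-\chi$ is the multiplication by any integer of some residue class. We take $z$ in this class. We define a homomorphism $\Psi:\Delta\to\T$ as follows. It is the identity on the torsion. It sends each element $\omega$ of a fixed basis of a free complement to a solution of $z\Psi(\omega)=-\chi(\omega)$ at distance at most $1/z$ from $\omega$. Thus $z\Psi=-\chi$, and $\Psi(\omega)\to\omega$ as $z\to+\infty$, for each $\omega$ in $\Delta$.

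By Kronecker's theorem, the maps $\omega\mapsto G\omega$, $G\in\Z$, are dense in the compact group of homomorphisms from $\Delta$ to $\T$. They enter each neighbourhood of $\Psi$ with bounded gaps. So we can choose $G$ between $h_n^{1+\eta/4}$ and $2h_n^{1+\eta/4}$, and then $\lambda$ in $\Lambda$, so that, as $n\to+\infty$,
$$G\omega\to\Psi(\omega)\ \text{ for all } \omega\in\Delta,\qquad \lambda=\kappa+\frac1{pzG}+o\Big(\frac1G\Big).$$
Let $\Phi=(\Phi_0,\lambda)$ and $\Delta'=\Delta_0+\Z\lambda$. The index in the statement is divided by $p$, and $\|zG\Phi\|\to0$ as $n\to+\infty$.

We check (\ref{hyp}) for the vector $G\Phi$ and $X=z^2$. Let $m=(m',s)$ with $|m|\leq Q$, and $\omega=m'\cdot\Phi_0+s\kappa$. Then $m\cdot G\Phi$ tends to $\Psi(\omega)+s/(pz)$. If $\omega\neq0$, this limit is close to $\omega$. If $\omega=0$ and $s\neq0$, its distance to zero is at least $1/(pz)>Q/X$. If $\omega=0$ and $s=0$, then $m\cdot G\Phi=0$. So Proposition \ref{ret} gives a sequence $(g_l)$, and we put
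$$h'_{n+1}=Gz,\qquad h'_{n+1+l}=Gg_l,\quad l\geq1.$$
For $Gz$ we use the chain $1,G,\dots,G$. For $Gg_l$ we use $1$ followed by $G$ times the chain of $g_l$. As $z\leq g_1/z\leq3z$, this tail is $(2D+5,\eta)$-tame. Also $h_n^{1+\eta/4}\leq Gz\leq h_{n+1}$. Hence $h'$ is admissible, $E_{n+1}(h',\cdot)$ is as small as we wish on any fixed finite set of integer combinations of the coordinates of $\Phi$, and $E_n(h',\Theta)<\varepsilon$.

It remains to estimate $d_i(h',\Delta')$. Fix a finite sum with $\int|t_i-\sum c_\omega F_\omega|\,d\mu<\alpha$ on $Y(h)$, where the $\omega$ are in $\Delta$. On $Y(h')$, write $t$ for $t_{n+1}$ and $u=t/(Gz)$. As $Gz\leq h_{n+1}$, the average of $|t_i-\sum c_\omega\ee(\omega t)|$ over $0\leq t<Gz$ tends to this integral. Write $\omega=\omega_0+s\kappa$, with $\omega_0\in\Delta_0$ and $0\leq s<p$. Uniformly in $t$,
$$\ee(\omega t)=\ee\big((\omega_0+s\lambda)t\big)\,\ee(-su/p)+o(1),\qquad \ee(u)=\ee\big((p\lambda-p\kappa)t\big)+o(1),$$
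and both $\omega_0+s\lambda$ and $p\lambda-p\kappa$ are in $\Delta'$. Before choosing $Q$, we approximate the functions $\ee(-su/p)$ in $L^1[0,1]$ by trigonometric polynomials in $u$. Substituting them, we approximate $\sum c_\omega\ee(\omega t)$ in the mean by a sum $\sum c'_{\omega'}\ee(\omega't)$, where the coefficients are fixed and the $\omega'$ are fixed integer combinations of the coordinates of $\Phi$. By (\ref{eig}) we can replace $\ee(\omega't)$ by $F_{\omega'}$, and we get $d_i(h',\Delta')<\alpha$. \qed

\subsection{Passing to the limit}

\begin{proposition}\label{lim} There is a $(2D+5,\eta/4)$-tame sequence $h$ such that $(Y(h),S,\mu)$ is ergodic, with discrete spectrum and group of eigenvalues $\Lambda$. \end{proposition}
{\bf Proof}\\
We enumerate $\Lambda=\{\theta_1,\theta_2,\dots\}$. We build admissible sequences $h^i$, increasing indices $n_i$, numbers $\varepsilon_i>0$ and increasing finite sets $\Theta_i\subset\Lambda$ with $\theta_i\in\Theta_i$, such that
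\begin{itemize}
\item[(a)] for $1\leq j\leq i$, $h^i$ agrees with $h^j$ up to $n_j$, and $E_{n_j}(h^i,\Theta_j)<\varepsilon_j$;
\item[(b)] every $h$ which agrees with $h^i$ up to $n_i$, and has $E_{n_i}(h,\Theta_i)\leq\varepsilon_i$, satisfies $d_i(h,\Theta_i)<2^{-i}$.
\end{itemize}
We start from $h^0_n=2^{2^n}$ and $\Theta_0=\emptyset$. We go from $h^{i-1}$ to $h^i$ by finitely many applications of the two previous lemmas. Each one is made at a large index $n$, with $E_n(h',\Theta_{i-1})$ so small that the strict inequalities (a), $j<i$, are preserved.

First we apply Lemma \ref{graft} with ${\mathcal K}=\Theta_{i-1}$ and $\theta=\theta_i$. By (iii), the new sequence $h$ satisfies $d_i(h,{\mathcal K})<2^{-i}$ for some finite ${\mathcal K}\subset\Gamma(h)$ which contains $\Theta_{i-1}$ and $\theta_i$. Next we apply Lemma \ref{graft} to this set and to its successive images, preserving the last inequality by Lemma \ref{stab}. Each application decreases the number of elements outside $\bar\Lambda$, so we reach a subset of $\bar\Lambda$. Then we apply Lemma \ref{root} repeatedly, starting from the group generated by this subset, with $\Theta=\Theta_{i-1}\cup\{\theta_i\}$, until the group is contained in $\Lambda$. We obtain $h^i$ and a finite $\Theta_i\subset\Lambda\cap\Gamma(h^i)$, containing $\Theta$, with $d_i(h^i,\Theta_i)<2^{-i}$. Lemma \ref{stab} provides $\varepsilon_i$, and any large enough $n_i$ gives (a) and (b).

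The $h^i$ converge to a sequence $h$, and so do their chains of divisors, which we keep on the unchanged initial segments. By (a) and Fatou's lemma, $E_{n_i}(h,\Theta_i)\leq\varepsilon_i$ for all $i$. So $h$ is a tame sequence of heights, $\Lambda\subset\Gamma(h)$, and $d_i(h,\Lambda)<2^{-i}$ by (b).

Let $\mathcal B$ be the $\sigma$-algebra generated by the $F_\theta$, $\theta\in\Lambda$. By rounding to the nearest integer, $t_i$ coincides with a $\mathcal B$-measurable function outside a set of measure $2^{1-i}$. Each $t_j$ is a function of $t_i$ for all $i\geq j$, so it is $\mathcal B$-measurable modulo null sets. As in Lemma \ref{graft}, it follows that the $F_\theta$, $\theta\in\Lambda$, span $L^2$. Their eigenvalues are distinct and run through $\Lambda$, which gives the result. \qed\\

Theorem \ref{main} follows from Proposition \ref{lim}, Theorem \ref{real} and the theorem of Halmos and von Neumann, with $N(d)=2\nu^2$.

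The first assertion of Corollary \ref{tori} is the case where $\Lambda$ is generated by the coordinates of the angle. A minimal linear flow on $\T^{d+1}$ is the suspension of a minimal rotation of $\T^d$ under a constant roof $c$. The same suspension of the exchange $T$ is the vertical flow on the rectangle $[0,1]\times[0,c]$, with its vertical sides identified and its top glued to its bottom by $T$. This gives the second assertion.

\section{Number of intervals}

An eigenvalue can be read, up to an error of order $1/n$, on a trajectory of length $n$. Theorem \ref{dim} comes from the fact that exchanges of $k$ intervals have few trajectories.\\

{\bf Proof of Theorem \ref{dim}}\\
Let $T$ be an ergodic exchange of $k$ intervals, with eigenfunctions $F_1,\dots,F_d$ of modulus one for the eigenvalues $\theta_1,\dots,\theta_d$. Trajectories separate points, since otherwise a power of $T$ would be the identity on an interval. So there are functions $f_j$ of the first $L$ letters of the trajectory, with values in ${\mathbb Q}[i]$, such that $|f_j|\leq2$ and $\int|F_j-f_j|<1/10$. There are countably many choices for $L$ and the $f_j$, so we may fix them. Let $x$ be a recurrent nonperiodic point for which the ergodic theorem holds for the $|F_j-f_j|$.

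For infinitely many $n$, $T^nx$ is closer to $x$ than all the $T^tx$, $0<t<n$. Replacing $T^nx$ by $x$ then does not change the order of the points $Tx,\dots,T^nx$. Hence the cyclic permutation $x\to Tx\to\dots\to T^{n-1}x\to x$, read on the ranks of these points, is determined by the permutation of $T$ and the number of points in each interval. So the trajectory of $x$ of length $n$, seen as a cyclic word, belongs to a set of at most $k!\,(n+1)^{k-1}$ cyclic words which does not depend on $T$.

On each of these cyclic words we mark four nearly equidistant positions. For large $n$, one of the four subwords of length $\lfloor n/2\rfloor+L$ which start at a mark lies inside the trajectory. Let $c_{j,t}$ be the values of $f_j$ read along this subword. Then, for every $j$,
$$\Big|\sum_{0\leq t<\lfloor n/2\rfloor}c_{j,t}\,\ee(-t\theta_j)\Big|\geq\lfloor n/2\rfloor-\frac n{10}\geq\frac n3.$$
As a function of $\theta_j$, this sum has derivative $O(n^2)$, and the square of its $L^2$ norm is $O(n)$. So the inequality confines $\theta_j$ to a bounded number of intervals of length $1/n$.

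Thus, for infinitely many $n$, the point $(\theta_1,\dots,\theta_d)$ lies in a union of $O(n^{k-1})$ cubes of side $1/n$ which does not depend on $T$. As $\sum n^{k-1-s}$ converges for $s>k$, the Hausdorff dimension is at most $k$.

Almost every rotation of $\T^d$ is minimal, so $N(d)\geq d$. Finally, for almost every point of $\T^{\N}$ and every $k$, the first $k+1$ coordinates avoid the null set attached to $k$. \qed\\

The value of $N(d)$ given by our proof is much larger than $d$, and we do not know whether a linear bound holds. Our isomorphisms are only measurable; it would be interesting to know which rotations are continuous factors of interval exchanges, as in \cite{arn}. In infinite rank, Theorem \ref{dim} excludes almost all groups of eigenvalues while \cite{gp} shows that some do occur, and we have no characterization of them.

\end{document}
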